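\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\oo}{\mathbf o}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ii}{\mathrm i}
\newcommand{\LL}{\mathcal L}
\newcommand{\GE}{\Gamma_{\!\mathrm E}}

\title{Counting in Infinite Measure for Geometrically Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a Hadamard manifold with curvature $-B^2\le K_X\le -A^2<0$, and let $\Gamma$ be a discrete, torsion-free, non-elementary, geometrically finite group of isometries of $X$ with at least one cusp. Let $\xi_1,\dots,\xi_l$ represent the orbits of parabolic points in the limit set $\Lambda$, and let $P_1,\dots,P_l$ be their stabilizers. The \emph{orbital function} and the \emph{Poincar\'e series} of $\Gamma$ are
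\[
v_\Gamma(\xx,\yy;R)=\sharp\{\gamma\in\Gamma: d(\xx,\gamma\yy)\le R\},\qquad
P_\Gamma(\xx,\yy,s)=\sum_{\gamma\in\Gamma}e^{-sd(\xx,\gamma\yy)} .
\]
The group is \emph{convergent} or \emph{divergent} according to the behaviour of this series at its critical exponent $\delta=\delta_\Gamma$. It is \emph{exotic} if $\delta_{P_i}=\delta$ for some $i$. We fix an origin $\oo$ and write $|\gamma|=d(\oo,\gamma\oo)$ and $v_G(R)=v_G(\oo,\oo;R)$ for $G\subset\Gamma$. We study two questions.

\smallskip
1) Which behaviours of the functions $v_{P_i}$ occur in exotic lattices of each type?

2) How do the functions $v_{P_i}$ determine the asymptotics of $v_\Gamma$?

\smallskip
The general answer to the second question involves the Patterson density $(\mu_\xx)$ and the Bowen--Margulis measure $m_\Gamma$.

\begin{theo}[Margulis, Roblin \cite{R}]
If $m_\Gamma$ is finite, then $v_\Gamma(\xx,\yy;R)\sim\frac{\|\mu_\xx\|\|\mu_\yy\|}{\delta\|m_\Gamma\|}e^{\delta R}$. Otherwise $v_\Gamma(\xx,\yy;R)=o(e^{\delta R})$.
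\end{theo}

By Dal'bo, Otal and Peign\'e \cite{DOP}, the series $\sum_{p\in P_i}e^{-\delta|p|}$ always converge, and $m_\Gamma$ is finite exactly when $\Gamma$ is divergent and all the series $\sum_{p\in P_i}|p|e^{-\delta|p|}$ converge.

When $m_\Gamma$ is infinite, the sharper results that we know of for geometrically finite groups all rest on a ping-pong coding. Dal'bo, Peign\'e, Picaud and Sambusetti \cite{DPPS} built convergent lattices in all dimensions and exotic divergent lattices in dimension $2$, and left the higher dimensional divergent case open. For some of their surfaces they proved $v_\Gamma\asymp e^{\delta R}/(R^{1-\kappa}L(R))$, with $\frac12<\kappa<1$ and $L$ slowly varying.\footnote{A positive measurable function $f$ is \emph{regularly varying of index $\alpha$} if $f(\lambda R)/f(R)\to\lambda^\alpha$ for all $\lambda>0$, and \emph{slowly varying} if $\alpha=0$. We use freely the uniform convergence theorem, Potter's bounds, the monotone density theorem and Karamata's theorems \cite[Chapter 1]{BGT}.} Vidotto \cite{V} obtained an equivalent for $0<\kappa\le1$, for divergent Schottky products satisfying a pointwise bound on the $v_{P_i}$. Peign\'e, Tapie and Vidotto \cite{PTV} proved $v_\Gamma\sim Ce^{\delta R}L(R)/R^\alpha$ for certain convergent Schottky products when $1<\alpha<2$, and left the range $\alpha\ge2$ open.

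Our first result settles the existence problem of \cite{DPPS}.

\begin{theo}\label{exist}
Let $\Gamma\backslash\mathbb H^N$ be any non-compact hyperbolic manifold of finite volume, $N\ge2$. Let $\omega>2$ and $0<\varepsilon<1$. Let $w$ be a smooth, positive, integrable function on $[0,\infty)$ such that $(\log w)'$ and $(\log w)''$ tend to $0$. Then this manifold carries two complete metrics of finite volume, with curvature in $[-\omega^2-\varepsilon,-1+\varepsilon]$, for which
\[
\delta_\Gamma=\delta_{P_i}=(N-1)\omega/2,\qquad v_{P_i}(R)\sim c_i\,e^{\delta_\Gamma R}w(R)\quad(c_i>0,\ 1\le i\le l).
\]
The group $\Gamma$ is convergent for the first metric and divergent for the second.
\end{theo}

The pinching is almost optimal. Indeed, lattices satisfy $\delta_\Gamma\ge(N-1)A$ and $\delta_{P_i}\le(N-1)B/2$ \cite{DPPS1}, so an exotic lattice requires $B\ge2A$.

Our main result is a counting theorem for arbitrary divergent geometrically finite groups. Write $(\cdot|\cdot)$ for the Gromov product at $\oo$, $\Delta_y$ for the Dirac mass at $y$ and $\GE$ for Euler's function. Set
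\[
\sigma_i=\int_{P_i\backslash(\Lambda\setminus\{\xi_i\})}e^{2\delta(\xi_i|x)}d\mu_\oo(x),\qquad
F_i=\sum_{p\in P_i}e^{-\delta|p|}\Delta_{|p|},\qquad F=\sum_i\sigma_i^2F_i,
\]
\[
M(R)=\int\min(y,R)F(dy),\qquad
I(\eta)=\limsup_{R\to\infty}M(R)\int_{[(1-\eta)R,\,R-1]}\frac{R-y}{M(R-y)^2}F(dy).
\]
The function $M$ is concave and nondecreasing. It is unbounded exactly when $m_\Gamma$ is infinite.

\begin{theo}\label{main}
Assume that $\Gamma$ is divergent and $m_\Gamma$ is infinite. For $0<\kappa\le1$ the following are equivalent:

{\bf (i)} $e^{-\delta R}v_\Gamma(R)$ is regularly varying of index $\kappa-1$;

{\bf (ii)} $M$ is regularly varying of index $1-\kappa$, and $I(\eta)\to0$ as $\eta\to0$.

\noindent When they hold, for all $\xx,\yy\in X$,
\begin{equation}\label{formula}
v_\Gamma(\xx,\yy;R)\ \sim\ \frac{\|\mu_\xx\|\,\|\mu_\yy\|}{\delta\,\GE(\kappa)\GE(2-\kappa)}\;\frac{e^{\delta R}}{M(R)} .
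\end{equation}
In {\rm(ii)}, the second condition follows from the first if $\kappa>\frac12$, or if $v_{P_i}(R)=O(e^{\delta R}M(R)/R^2)$ for all $i$.
\end{theo}

The last sentence covers the hypotheses of \cite{DPPS} and of \cite{V}. Thus the two-sided bound of \cite{DPPS} becomes an equivalent with an explicit constant, the Schottky assumption of \cite{V} disappears, and the pointwise bound of \cite{V} is replaced by a necessary and sufficient condition.

In the convergent case the role of $\sigma_i$ is played by the Eisenstein series $E_i(\xx)=\sum_{\gamma\in P_i\backslash\Gamma}e^{-\delta\mathcal B_{\xi_i}(\gamma\xx,\oo)}$, where $\mathcal B$ is the Busemann cocycle. The next result includes the range left open in \cite{PTV}.

\begin{theo}\label{conv}
Assume that $\Gamma$ is convergent and that $v_{P_i}(R)=(c_i+o(1))e^{\delta R}w(R)$ for all $i$, where $c_i\ge0$ and $w$ is regularly varying of index $-\alpha<-1$. Then the $E_i$ are finite and
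\[
v_\Gamma(\xx,\yy;R)=\Big(\sum_ic_iE_i(\xx)E_i(\yy)+o(1)\Big)e^{\delta R}w(R).
\]
\end{theo}

\begin{coro}\label{cor}
Let $L$ be slowly varying. On every non-compact hyperbolic manifold of finite volume, each of the following is realized by a complete metric of finite volume and pinched negative curvature.

{\bf (a)} Given $0<\kappa<1$: $\Gamma$ is divergent and $v_\Gamma(\xx,\yy;R)\sim C_{\xx,\yy}\,e^{\delta R}/(R^{1-\kappa}L(R))$.

{\bf (b)} Given $\alpha>1$: $\Gamma$ is convergent and $v_\Gamma(\xx,\yy;R)\sim C_{\xx,\yy}\,e^{\delta R}L(R)/R^{\alpha}$.

{\bf (c)} Given $0<\kappa<\frac12$: $\Gamma$ is divergent and $F_i((R,\infty))\sim C_iR^{-\kappa}$ for all $i$, but $R^{1-\kappa}e^{-\delta R}v_\Gamma(R)$ is unbounded.
\end{coro}

By (c), the threshold $\frac12$ in Theorem \ref{main} cannot be lowered.

Theorem \ref{exist} is proved in Section 3. In Section 4 we replace the coding by a partition of unity, and show that near the critical line $P_\Gamma$ is a meromorphic function of $s$ and of the $l$ parabolic Poincar\'e series. Section 5 derives the counting results from this fact.

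\smallskip
\noindent{\bf Remark.} Several ideas come from earlier work. The deformation of the cusps is a variant of that of \cite{DPPS}, and the search for a critical parameter goes back to Peign\'e \cite{P}; we replace their spectral argument by a direct one. Counting through transfer operators is due to Lalley \cite{La}. Covers of a limit set by domains of expansion and parabolic neighbourhoods appear, for instance, in \cite{W}, and a coding with cusps in constant curvature is built in \cite{LP}. For random walks, the analogue of \eqref{formula} is due to Garsia--Lamperti \cite{GL}, Erickson \cite{E} and Uchiyama \cite{U}. The condition on $I(\eta)$ is the criterion of Caravenna and Doney \cite{CD}. Our descending induction is close in spirit to Doney's use of generalized Green functions \cite{Do}. These renewal theorems require independence, and we do not use them.

\section{Geometry of negatively curved manifolds with cusps}

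\subsection{Setting}

Every point of $\Lambda$ is radial or parabolic. The group $P_i$ preserves the horospheres centred at $\xi_i$ and acts cocompactly on $\Lambda\setminus\{\xi_i\}$. There are closed horoballs $\mathcal H_i$ centred at $\xi_i$ whose translates are pairwise disjoint or equal, and miss $\Gamma\oo$ \cite{Bow,R}. If $\Gamma$ is divergent, its Patterson density is unique up to scaling, has no atom, and has support $\Lambda$ \cite[Chapter 1]{R}.

Except in Section 3, we rescale the metric so that $K_X\le-1$. For $x,y\in X\cup\partial X$ put
\[
\rho(x,y)=e^{-(x|y)},\qquad \bb(\gamma,x)=\mathcal B_x(\gamma^{-1}\oo,\oo)=|\gamma|-2(\gamma^{-1}\oo|x).
\]
Here $\mathcal B_x(\xx,\yy)=d(\xx,x)-d(\yy,x)$ for $x\in X$, extended by continuity to $\partial X$. Then $\bb(\gamma\gamma',x)=\bb(\gamma,\gamma'x)+\bb(\gamma',x)$, $|\bb(\gamma,x)|\le|\gamma|$, and
\begin{equation}\label{conf}
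\rho(\gamma x,\gamma y)=e^{-(\bb(\gamma,x)+\bb(\gamma,y))/2}\rho(x,y).
\end{equation}
Nica and \v Spakula \cite{NS} proved that in a CAT$(-1)$ space
\begin{equation}\label{tri}
\rho(x,y)\le\rho(x,z)+\rho(z,y)\qquad\text{for all }x,y,z.
\end{equation}
So $\rho$, replaced by $0$ on the diagonal, is a distance on the compact space $Z=\Gamma\oo\cup\Lambda$, and each function $\rho(x,\cdot)$ is $1$-Lipschitz. The points of $\Gamma\oo$ are isolated in $Z$.

\subsection{Parabolic groups}

\begin{lem}\label{geo}
{\rm(i)} The distance from $\gamma\oo$ to $\Lambda$ in $Z$ is $O(e^{-|\gamma|})$.

{\rm(ii)} For $p\in P_i$ one has $\rho(p^{-1}\oo,\xi_i)=e^{-|p|/2}$. Uniformly for $x$ outside a neighbourhood of $\xi_i$,
\[
\bb(p,x)=|p|-2(\xi_i|x)+O(e^{-|p|/2}),\qquad\rho(px,\xi_i)=O(e^{-|p|/2}).
\]

{\rm(iii)} There is a Lipschitz function $\psi_i\ge0$ on $Z$, vanishing near $\xi_i$, with $\sum_{p\in P_i}\psi_i(px)=1$ for $x\neq\xi_i$.
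\end{lem}

\begin{proof}
By \eqref{tri}, for every $x$ there is $\zeta(x)\in\Lambda$ with $\rho(x,\zeta(x))\ge\frac12\operatorname{diam}\Lambda$. For $\zeta=\zeta(\gamma^{-1}\oo)$, formula \eqref{conf} gives $\rho(\gamma\oo,\gamma\zeta)=e^{-|\gamma|}/\rho(\gamma^{-1}\oo,\zeta)$, whence (i).

The first identity in (ii) says that $\bb(p,\xi_i)=0$. The two estimates then follow from \eqref{tri} and \eqref{conf}. They show that $P_i$ acts properly on $Z\setminus\{\xi_i\}$.

This action is also cocompact. Indeed, $\gamma\oo$ is at bounded distance from the geodesic joining $\xi_i$ to $\gamma\zeta(\gamma^{-1}\xi_i)$. An element of $P_i$ moves the latter endpoint into a fixed compact subset of $\Lambda\setminus\{\xi_i\}$. As the orbit misses $\mathcal H_i$, it moves $\gamma\oo$ outside a fixed neighbourhood of $\xi_i$. Now take a Lipschitz function $\psi\ge0$ vanishing near $\xi_i$ and positive on a compact set that meets every orbit, and put $\psi_i=\psi/\sum_p\psi\circ p$.
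\end{proof}

For $\yy\in X$ we have $d(\yy,p\yy)=2d(\oo,\yy)+\bb(p,\yy)-2(\yy|p\yy)$. Hence, as $p\to\infty$ in $P_i$,
\begin{equation}\label{origin}
d(\yy,p\yy)=|p|+2\mathcal B_{\xi_i}(\yy,\oo)+o(1).
\end{equation}
Moving the origin to $\yy$ multiplies $\sigma_i$ and $E_i$ by $e^{\delta\mathcal B_{\xi_i}(\yy,\oo)}$. So the constant in Theorem \ref{conv} does not change. The atoms of $F$ move by bounded amounts and their masses are multiplied by $1+o(1)$, so an unbounded $M$ is replaced by an equivalent function. Moreover
\begin{equation}\label{ell}
\ell:=\limsup_{r\to\infty}M(r)F([r,r+1])\le C\,I(\eta)
\end{equation}
with $C$ independent of $\eta$. Thus the condition $I(\eta)\to0$ forces $\ell=0$, and is then insensitive to bounded moves of the atoms or of the cut-off $R-1$. Condition (ii) of Theorem \ref{main} therefore depends neither on the origin nor on the scaling. \emph{In proving the two counting formulas we may assume $\yy=\oo$, and $\|\mu_\oo\|=1$ in the divergent case.}

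\section{Proof of Theorem \ref{exist}: construction of exotic lattices}

\subsection{A family of metrics in the cusps}

In this section $n=N-1$ and $\delta=n\omega/2>n$. The hyperbolic metric, with distance $d_{\mathbb H}$, reads $e^{-2t}dx^2+dt^2$ on $\mathcal H_i=\R^n\times[0,\infty)$. The group $P_i$ acts freely and cocompactly on $\R^n$ by Euclidean isometries.

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,0]$ and to $1$ near $+\infty$, with $(\omega-1)\vartheta'\le\varepsilon/2$. Put $q(t)=\frac1n\frac{d}{dt}\log w(2t)$. For $b\ge a>0$ set
\[
h_b(t)=1+(\omega-1)\vartheta(t-a)+q(t)\vartheta(t-b),\qquad\tau_b(t)=\exp\Big(-\int_0^th_b\Big).
\]
Replace the metric by $\tau_b^2dx^2+dt^2$ in all translates of the $\mathcal H_i$, and call $d_b$ the new distance. The sectional curvatures there lie between $-h_b^2$ and $-h_b^2+h_b'$. We take $a$ so large that $|q|\le1$ on $[a,\infty)$ and that, for all $b\ge a$, the curvature lies in $[-\omega^2-\varepsilon,-1+\varepsilon]$. Then $1\le h_b\le\omega+1$. In particular $d_b\le d_{\mathbb H}$, and the quotient is complete and has finite volume. With constants independent of $a$ and $b$,
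\begin{equation}\label{tau}
e^{-2\delta t}\tau_b(t)^{-n}\asymp e^{-n(\omega-1)a}\,\frac{w(2\max(t,b))}{w(2b)}\qquad(t\ge a).
\end{equation}
For large $t$, the left side is a constant multiple of $w(2t)$.

\begin{lem}\label{cusp}
{\rm(i)} For the distance $d_b$, one has $v_{P_i}(R)\asymp\tau_b(R/2)^{-n}$, uniformly in $a$, $b$ and $R\ge0$.

{\rm(ii)} For fixed $a,b$, one has $v_{P_i}(R)\sim c_ie^{\delta R}w(R)$ with $c_i>0$.

{\rm(iii)} If $|b-b'|\le1$, then $d_{b'}\le e^{|b-b'|}d_b$, and $|d_b(\oo,p\oo)-d_{b'}(\oo,p\oo)|$ is uniformly bounded on $P_i$.
\end{lem}

\begin{proof}
We use Clairaut's relation, as in \cite{PTV}. Take two points of $\partial\mathcal H_i$ at Euclidean distance $\lambda$. The geodesic joining them stays in the convex set $\mathcal H_i$. Let $d$ be its length, $t$ its maximal height, and $f(s)=\tau_b(t)/\tau_b(t-s)$. Then
\[
\lambda\tau_b(t)=2\int_0^t\frac{f^2}{\sqrt{1-f^2}}\,ds,\qquad d-2t=2\int_0^t\Big(\frac1{\sqrt{1-f^2}}-1\Big)ds.
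\]
We have $e^{-(\omega+1)s}\le f(s)\le e^{-s}$. So $d=2t+O(1)$ and $\max(1,\lambda)\,\tau_b(t)\asymp1$, uniformly in $a$ and $b$. As $t\to\infty$ we have $f(s)\to e^{-\omega s}$, so both integrals have positive limits. The number of points of a $P_i$-orbit in a Euclidean ball of radius $\lambda$ is equivalent to a multiple of $\lambda^n$. This gives (i) and, with \eqref{origin}, (ii). Finally $|\log(\tau_b/\tau_{b'})|\le|b-b'|$. This gives the first part of (iii). It also shows that, for given $\lambda$, the heights $t$ for $b$ and $b'$ differ by $O(1)$.
\end{proof}

\subsection{The critical parameter}

Put $\Sigma(b)=\sum_\gamma e^{-\delta d_b(\oo,\gamma\oo)}$. Let $X_0$ be the complement of the open horoballs, where all our metrics agree. Choose a compact set $\mathcal K\subset X_0$ containing $\oo$, with $\Gamma\mathcal K=X_0$ and $\partial\mathcal H_i\subset P_i\mathcal K$. Choose $r_0$ so that every point of $\mathcal K$ is joined to $\oo$ by a path in $X_0$ of length at most $r_0$. A geodesic crossing a translate of $\mathcal H_i$ enters it in some $g\mathcal K$ and leaves it in some $gp\mathcal K$, with $p\in P_i$.

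\begin{lem}\label{ends}
If $a$ is large, then $\Sigma(a)<\infty$, and $\Sigma(b)=\infty$ for all large $b$.
\end{lem}

\begin{proof}
Both arguments follow \cite{DPPS}. Cut the $d_a$-geodesic $[\oo,\gamma\oo]$ at the entry and exit points of the horoballs in which it exceeds height $a$. This gives $\gamma=g_0p_1g_1\cdots p_kg_k$, with $p_j\in\bigcup P_i$ and $d_a(\oo,p_j\oo)\ge2a-2r_0$. The pieces have lengths at least $d_a(\oo,p_j\oo)-2r_0$ and $d_{\mathbb H}(\oo,g_j\oo)-2r_0$ respectively, because the latter lie where the metric is hyperbolic. Hence $\Sigma(a)\le\sum_{k\ge0}H^{k+1}\Theta^k$, where
\[
H=e^{2\delta r_0}\sum_{g\in\Gamma}e^{-\delta d_{\mathbb H}(\oo,g\oo)},\qquad
\Theta=e^{2\delta r_0}\sum_{\substack{p\in\bigcup P_i\\ d_a(\oo,p\oo)\ge2a-2r_0}}e^{-\delta d_a(\oo,p\oo)}.
\]
The number $H$ is finite since $\delta>n$. By \eqref{tau} and Lemma \ref{cusp}(i), $\Theta\le Ce^{-n(\omega-1)a}(1+1/w(2a))$. This tends to $0$ because $w(2a)=e^{o(a)}$. So $\Sigma(a)<\infty$ for large $a$.

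Fix such an $a$. The same estimates give $\sum_{p\in P_1}e^{-\delta d_b(\oo,p\oo)}\ge C_a(b-a)$ with $C_a>0$. Let $g\in\Gamma$ be a high power of a hyperbolic element whose fixed points lie in the interior of a fundamental domain of $P_1$ in $\R^n$. By ping-pong, the words $p_1g\cdots p_kg$ with $p_j\in P_1\setminus\{1\}$ are distinct. Therefore
\[
\Sigma(b)\ge\sum_{k\ge1}\Big(e^{-\delta d_{\mathbb H}(\oo,g\oo)}\sum_{p\in P_1\setminus\{1\}}e^{-\delta d_b(\oo,p\oo)}\Big)^k,
\]
which is infinite for large $b$.
\end{proof}

\begin{lem}\label{open}
The set $\{b:\Sigma(b)<\infty\}$ is open in $[a,\infty)$.
\end{lem}

\begin{proof}
Suppose $\Sigma(b)<\infty$. Let $Q$ be the finite set of those $\gamma$ with $d_b(\oo,\gamma\oo)\le2R+4r_0$. Let $S$ be the set of $\gamma\in\bigcup_iQP_i$ with $d_b(\oo,\gamma\oo)\ge R/2-r_0$. Put
\[
\Theta(b')=e^{2\delta r_0}\sum_{\gamma\in S}e^{-\delta d_{b'}(\oo,\gamma\oo)}.
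\]
The tails of $\Sigma(b)$ tend to $0$, so we can fix $R$ with $\Theta(b)<1$. By Lemma \ref{cusp}(iii) and dominated convergence, $\Theta(b')<1$ for $b'$ close to $b$. We may also assume $\frac12d_b\le d_{b'}\le2d_b$.

On the $d_{b'}$-geodesic $[\oo,\gamma\oo]$, let $x_0=\oo$ and let $x_{j+1}$ be the first point of $X_0$ at distance at least $R$ beyond $x_j$. Stop at $x_k$, when less than $R$ remains. Either $d_{b'}(x_j,x_{j+1})=R$, or $x_{j+1}$ is the exit point of a horoball entered within distance $R$ of $x_j$. So we can choose successively $\gamma_0=1,\gamma_1,\dots,\gamma_k$ with $x_j\in\gamma_j\mathcal K$ and $s_j=\gamma_j^{-1}\gamma_{j+1}\in S$. Moreover $\gamma_k^{-1}\gamma\in Q$, and
\[
d_{b'}(\oo,\gamma\oo)\ge\sum_{j<k}\big(d_{b'}(\oo,s_j\oo)-2r_0\big).
\]
Hence $\Sigma(b')\le\sharp Q\sum_k\Theta(b')^k<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $b^*=\inf\{b:\Sigma(b)=\infty\}$. By Lemmas \ref{ends} and \ref{open}, $a<b^*<\infty$ and $\Sigma(b^*)=\infty$. For $a\le b<b^*$ the group $\Gamma$ has exponent $\delta$ and is convergent, since $\Sigma(b)<\infty$ and $\delta_{P_i}=\delta$. By Lemma \ref{cusp}(iii) the exponent is continuous in $b$, so it is still $\delta$ at $b^*$. Take the metrics with $b=a$ and $b=b^*$.
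\end{proof}

\section{A transfer operator without coding}

We return to the general setting. Let $\mathbb L$ be the space of $\frac12$-H\"older functions on $Z$, with norm $\|f\|=|f|_\infty+[f]$. Put $\pi_s(\gamma)f(x)=e^{-s\bb(\gamma,x)}f(\gamma x)$.

\subsection{A partition of unity}

Fix $0<c_0<\min_{\gamma\ne1}|\gamma|$. For $a\in\Gamma$ consider the open set
\[
O_a=\{ax:\ x\in Z,\ \bb(a,x)>c_0\}=\{y\in Z:\ \mathcal B_y(\oo,a\oo)>c_0\}.
\]
These sets miss $\oo$. They cover the other orbit points and all the radial points.

Write each parabolic point as $g\xi_i$. It has an open neighbourhood $O\not\ni\oo$ such that $\bb(gp,x)>c_0$ whenever $p\in P_i$, $x\in\operatorname{supp}\psi_i$ and $gpx\in O$. Indeed, by Lemma \ref{geo} the inequality holds on $\operatorname{supp}\psi_i$ for all but finitely many $p$, and each compact set $gp\operatorname{supp}\psi_i$ misses $g\xi_i$. The compact set $Z\setminus\{\oo\}$ is covered by all the $O_a$ together with finitely many such neighbourhoods $O^j$, attached to distinct points $\eta_j=g_j\xi_{i_j}$.

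Consider the functions $e^{-|a|^2}\operatorname{dist}(\cdot,Z\setminus O_a)$ and $\operatorname{dist}(\cdot,Z\setminus O^j)$. Their sum is Lipschitz and bounded away from $0$ on $Z\setminus\{\oo\}$. Dividing by it there, we get Lipschitz functions $\theta_a$ and $\theta^j$, positive exactly on $O_a$ and $O^j$, with
\[
\sum_a\theta_a+\sum_j\theta^j=1_{Z\setminus\{\oo\}},\qquad\|\theta_a\|=O(e^{-|a|^2}).
\]
For $\operatorname{Re}s\ge\delta$ define
\[
\LL_sf=\sum_{a\in\Gamma}\pi_s(a)(\theta_af)+\sum_j\psi_{i_j}\sum_{p\in P_{i_j}}\pi_s(g_jp)(\theta^jf).
\]
Collecting terms, we find functions $q_a\ge0$, independent of $s$, such that
\begin{equation}\label{q}
\LL_sf=\sum_{a\in\Gamma}q_a\,\pi_s(a)f,\qquad q_a(x)>0\iff\bb(a,x)>c_0.
\end{equation}
Let $\widehat F_i(z)=\sum_{p\in P_i}e^{-(\delta+z)|p|}$ and $\mathbf F=(\widehat F_1,\dots,\widehat F_l)$. This map is continuous on $\operatorname{Re}z\ge0$. Set
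\[
\phi_{i,s}=\psi_i\,\rho(\xi_i,\cdot)^{-2s},\qquad
e_{i,s}(f)=\sum_{j:\,i_j=i}e^{-s\bb(g_j,\xi_i)}\theta^j(\eta_j)f(\eta_j).
\]

\begin{lem}\label{rank}
The series \eqref{q} converges absolutely in operator norm on $\mathbb L$. There is a holomorphic family of operators $\mathcal R(z)$, defined for $\operatorname{Re}z>-\frac14$, such that
\[
\LL_{s}f=\mathcal R(z)f+\sum_i\widehat F_i(z)\,e_{i,s}(f)\,\phi_{i,s}\qquad(s=\delta+z,\ \operatorname{Re}z\ge0).
\]
\end{lem}

\begin{proof}
All estimates below are locally uniform in $s\in\mathbb C$. The map $a$ is $e^{|a|}$-Lipschitz. The function $\bb(a,\cdot)=|a|+2\log\rho(a^{-1}\oo,\cdot)$ is $2e^{|a|}$-Lipschitz. So $\|\pi_s(a)\|\le Ce^{C|a|}$, and the first sum defining $\LL_s$ is entire in $s$. Since $\pi_s(g_jp)=\pi_s(p)\pi_s(g_j)$, it remains to show that for $p\in P_i$
\[
\big\|\psi_i\,\pi_s(p)f-e^{-s|p|}f(\xi_i)\phi_{i,s}\big\|\le Ce^{-(\operatorname{Re}s+1/4)|p|}\|f\|.
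\]
We have $\pi_s(p)f=e^{-s|p|}\rho(p^{-1}\oo,\cdot)^{-2s}f\circ p$, and it suffices to estimate norms on $\operatorname{supp}\psi_i$. There, $\rho(p^{-1}\oo,\cdot)^{-2s}-\rho(\xi_i,\cdot)^{-2s}$ is $O(e^{-|p|/2})$ and has bounded Lipschitz constant. So its $\frac12$-H\"older norm is $O(e^{-|p|/4})$. By Lemma \ref{geo}(ii) and \eqref{conf}, the norm of $f\circ p-f(\xi_i)$ there is $O(e^{-|p|/4}\|f\|)$.
\end{proof}

Let $\nu$ be a finite complex measure on $Z$ with $\nu\circ\pi_s(\gamma)=\nu$ for all $\gamma$. Since $\sum_p\psi_{i_j}(p^{-1}g_j^{-1}y)$ is the indicator function of $Z\setminus\{\eta_j\}$, we get
\[
\nu(f-\LL_sf)=f(\oo)\,\nu\{\oo\}+\sum_j\theta^j(\eta_j)f(\eta_j)\,\nu\{\eta_j\}.
\]
We apply this to
\[
\nu_s=\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\Delta_{\gamma\oo},\qquad\nu_{i,s}=\sum_{\gamma\in\Gamma/P_i}e^{-s\bb(\gamma,\xi_i)}\Delta_{\gamma\xi_i}.
\]
Unfolding with $\psi_i$ gives
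\begin{equation}\label{unfold}
\nu_{i,s}(1)=\sum_{\gamma\in\Gamma}\psi_i(\gamma\oo)e^{-s\bb(\gamma^{-1},\xi_i)}=\nu_s(\phi_{i,s}).
\end{equation}
So these measures are finite for $\operatorname{Re}s>\delta$, and also for $s=\delta$ if $\Gamma$ is convergent. For such $s$,
\begin{equation}\label{res}
\nu_s(f-\LL_sf)=f(\oo),\qquad\nu_{i,s}(f-\LL_sf)=e_{i,s}(f).
\end{equation}
If $\Gamma$ is divergent, the same computation applies to the atomless probability $\mu=\mu_\oo$ and gives $\mu\circ\LL_\delta=\mu$.

\subsection{The spectrum on the critical line}

We use Hennion's theorem \cite{H} in the following form. If a bounded operator $T$ on $\mathbb L$ satisfies $\|T^nf\|\le r_n\|f\|+C_n|f|_\infty$ for all $n$, then its essential spectral radius is at most $\liminf r_n^{1/n}$. (The unit ball of $\mathbb L$ is compact for $|\cdot|_\infty$.)

\begin{prop}\label{spec}
For $t\in\R$, the operator $1-\LL_{\delta+\ii t}$ is invertible on $\mathbb L$, unless $\Gamma$ is divergent and $t=0$. In that case $1$ is an isolated, algebraically simple eigenvalue. Its spectral projector is $f\mapsto\mu(f)h$, with $\mu(h)=1$ and $h(\oo)>0$.
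\end{prop}

\begin{proof}
Let $s=\delta+\ii t$ and $r=\lim|\LL_\delta^n1|_\infty^{1/n}$. By Lemma \ref{rank}, $\LL_s^nf=\sum_\gamma W_\gamma\cdot f\circ\gamma$ with $\sum\|W_\gamma\|<\infty$ and $\sum|W_\gamma|\le\LL_\delta^n1$. If $W_\gamma(x)$ and $W_\gamma(y)$ are both nonzero, then $\rho(\gamma x,\gamma y)\le e^{-nc_0}\rho(x,y)$ by \eqref{q} and \eqref{conf}. Otherwise $|W_\gamma(x)f(\gamma x)-W_\gamma(y)f(\gamma y)|\le|W_\gamma(x)-W_\gamma(y)|\,|f|_\infty$. Hence
\[
\|\LL_s^nf\|\le e^{-nc_0/2}|\LL_\delta^n1|_\infty[f]+C_n|f|_\infty,
\]
and the essential spectral radius of $\LL_s$ is at most $e^{-c_0/2}r$. The spectral radius of $\LL_\delta$ is at least $r$. So, if $r>0$, then $\LL_\delta$ has an eigenvalue of modulus at least $r$.

\emph{Convergent case.} Let $f$ be an eigenfunction of $\LL_s$ with eigenvalue of modulus at least $1$. Then $|f|\le\LL_\delta|f|$, while $\nu_\delta(|f|-\LL_\delta|f|)=|f(\oo)|$. So $\LL_\delta|f|(\oo)=|f(\oo)|=0$. As $q_a(\oo)>0$ for all $a\ne1$, the function $f$ vanishes on the dense set $\Gamma\oo$, which is absurd. Hence $r<1$, and $1-\LL_s$ is invertible.

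\emph{Divergent case.} Now $r\ge1$, because $\mu\circ\LL_\delta=\mu$. We first note:
\begin{equation}\label{star}
\text{if $g\in\mathbb L$ is nonnegative, vanishes on $\Lambda$ and satisfies $rg\le\LL_\delta g$, then $g=0$.}
\end{equation}
Indeed $g(\gamma\oo)=O(e^{-|\gamma|/2})$ by Lemma \ref{geo}(i), and $\LL_\delta^ng$ involves only orbit points with $|\gamma|\ge nc_0$. So $r^ng\le Ce^{-nc_0/2}|\LL_\delta^n1|_\infty$ for all $n$, which forces $g=0$.

Take an eigenfunction $f$ of $\LL_\delta$ with eigenvalue of modulus at least $r$. Then $r|f|\le\LL_\delta|f|$, and $\mu(|f|)>0$ by \eqref{star}. Integrating gives $r=1$. So the essential spectral radius of $\LL_s$ is less than $1$.

Suppose $\LL_sf=f\neq0$. Integrating $|f|\le\LL_\delta|f|$ shows that equality holds on $\Lambda$. By \eqref{star}, $f$ is not identically zero there. For each $x\in\Lambda$ the set $\{ax:\bb(a,x)>c_0\}$ is dense in $\Lambda$: take high powers of hyperbolic elements whose repelling point is not $x$. By \eqref{q}, $|f|>0$ on $\Lambda$. Equality in the triangle inequality then shows that the continuous function $u=f/|f|$ satisfies
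\[
u(ax)=e^{\ii t\bb(a,x)}u(x)\qquad\text{for }x\in\Lambda,\ \bb(a,x)>c_0.
\]
Take $p\in P_1\setminus\{1\}$ and $x\neq\xi_1$. Then $\bb(p^n,x)\to\infty$, with increments $\bb(p,p^nx)\to\bb(p,\xi_1)=0$. Since $u(p^nx)$ converges, $t=0$. By density $u$ is then constant, so $\mu(f)\ne0$.

Thus the linear form $\mu$ is injective on the kernel of $1-\LL_\delta$ and vanishes on its range. So $1$ is an algebraically simple eigenvalue. The eigenfunction $h$ with $\mu(h)=1$ is real, and positive on $\Lambda$. Applying \eqref{star} to $\max(-h,0)$ gives $h\ge0$. Finally $h(\oo)=\sum_aq_a(\oo)e^{-\delta|a|}h(a\oo)>0$.
\end{proof}

\subsection{The Poincar\'e series near the critical line}

Fix $\xx\in X$ and put $G(z)=P_\Gamma(\xx,\oo,\delta+z)$. For a function $\Psi(z,u)$ of $(z,u)\in\mathbb C\times\mathbb C^l$, we abbreviate $\Psi(z,\mathbf F(z))$ to $\Psi(z)$. We write $\partial_0=\partial/\partial z$ and $\partial_i=\partial/\partial u_i$.

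\begin{prop}\label{struct}
For each $t_0\in\R$ there are holomorphic functions $\Phi,D$ on a polydisc $\mathbb D$ centred at $(\ii t_0,\mathbf F(\ii t_0))$ such that $D(z)G(z)=\Phi(z)$ for $z$ near $\ii t_0$ with $\operatorname{Re}z>0$. Moreover:

{\rm(a)} if $t_0\ne0$, then $D=1$;

{\rm(b)} if $t_0=0$ and $\Gamma$ is convergent, then $D=1$ and $\partial_i\Phi(0)=E_i(\xx)E_i(\oo)$ for $1\le i\le l$;

{\rm(c)} if $t_0=0$ and $\Gamma$ is divergent, then $\Phi(0)=\|\mu_\xx\|$, $D(0)=0$ and $\partial_iD(0)=-\sigma_i^2$ for $1\le i\le l$.
\end{prop}

\begin{proof}
Let $s=\delta+z$ and $f_s(x)=e^{-s\mathcal B_x(\xx,\oo)}=e^{-sd(\oo,\xx)}\rho(\xx,x)^{-2s}$. This is an entire family in $\mathbb L$, and $G(z)=\nu_s(f_s)$. The operators
\[
\mathbf L(z,u)=\mathcal R(z)+\sum_iu_i\,e_{i,s}(\cdot)\,\phi_{i,s}
\]
depend holomorphically on $(z,u)$, and $\mathbf L(z,\mathbf F(z))=\LL_s$.

In cases (a) and (b) take $\Phi=\big((1-\mathbf L)^{-1}f_s\big)(\oo)$ and use \eqref{res}. In case (b), differentiating the inverse and using \eqref{res} and \eqref{unfold} gives
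\[
\partial_i\Phi(0)=\nu_\delta(\phi_{i,\delta})\,\nu_{i,\delta}(f_\delta)=E_i(\oo)E_i(\xx).
\]

In case (c), analytic perturbation theory \cite[Chapter VII]{K} gives a holomorphic simple eigenvalue $\lambda(z,u)$ of $\mathbf L$, with holomorphic projector $\Pi$. The operator $1-\mathbf L$ is invertible on $\ker\Pi$. Therefore $\mathbf T=\Pi+(1-\lambda)(1-\mathbf L)^{-1}(1-\Pi)$ is holomorphic. It satisfies $(1-\mathbf L)\mathbf T=1-\lambda$ and $\mathbf T(0)f=\mu(f)h$. Put $D=(1-\lambda)/h(\oo)$. By \eqref{res},
\[
D(z)\,\nu_s(f)=\frac{\mathbf T(z)f(\oo)}{h(\oo)},\qquad D(z)\,\nu_{i,s}(f)=\frac{e_{i,s}(\mathbf T(z)f)}{h(\oo)}.
\]
So we take $\Phi=\mathbf Tf_s(\oo)/h(\oo)$, and $\Phi(0)=\mu(f_\delta)=\|\mu_\xx\|$. Multiply \eqref{unfold} by $D(z)$ and let $z\downarrow0$. We obtain $e_{i,\delta}(h)/h(\oo)=\mu(\phi_{i,\delta})=\sigma_i$. Hence
\[
\partial_i\lambda(0)=\mu\big(\partial_i\mathbf L(0)h\big)=e_{i,\delta}(h)\,\mu(\phi_{i,\delta})=\sigma_i^2h(\oo).\qedhere
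\]
\end{proof}

\section{Counting for exotic groups}

The function $G$ is the Laplace transform of $U=\sum_\gamma e^{-\delta d(\xx,\gamma\oo)}\Delta_{d(\xx,\gamma\oo)}$. This measure has at most linear growth, since $v_\Gamma=O(e^{\delta R})$. For $\chi\in C_c^\infty(\R)$ put $\check\chi(r)=\frac1{2\pi}\int\chi(t)e^{\ii rt}dt$.

\begin{lem}\label{stone}
Let $\nu$ be a positive measure on $[0,\infty)$ of polynomial growth, $w$ a regularly varying function, and $c\ge0$. As $r\to\infty$, the following are equivalent:

{\rm(a)} $\int_{[0,r]}e^{\delta y}\nu(dy)=(c/\delta+o(1))e^{\delta r}w(r)$;

{\rm(b)} $\nu(r+\cdot)/w(r)$ tends vaguely to $c$ times Lebesgue measure;

{\rm(c)} $\check\chi*\nu(r)=(c\chi(0)+o(1))w(r)$ for all $\chi\in C_c^\infty(\R)$.
\end{lem}

\begin{proof}
Integration by parts gives (a)$\Rightarrow$(b). Under (b), Potter's bounds give $\nu([r+y,r+y+1])\le C(1+|y|)^Cw(r)$ for all $y$ and large $r$. So we may test against $e^{\delta y}1_{y\le0}$ and $\check\chi(-y)$, which gives (a) and (c).

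The implication (c)$\Rightarrow$(b) is Stone's classical argument. Choose $\chi$ with $\check\chi>0$ everywhere, and apply (c) to its translates. The Fourier transforms of the measures $\check\chi(-y)\nu(r+dy)/w(r)$ converge pointwise to that of $c\check\chi(-y)dy$. L\'evy's continuity theorem concludes.
\end{proof}

\subsection{The local expansion of $D$}

\begin{lem}\label{D}
In case {\rm(c)} of Proposition \ref{struct}, assume that $M$ is unbounded. Then $D(z)\sim z\int e^{-zy}dM(y)$ as $z\downarrow0$. If $M$ is regularly varying of index $1-\kappa$, with $0<\kappa\le1$, then
\[
D(\zeta/r)\sim\GE(2-\kappa)\,\zeta^\kappa\,M(r)/r\qquad(r\to\infty),
\]
uniformly for $|\zeta|=1$, $\operatorname{Re}\zeta\ge0$. In particular $|D(z)|\asymp|z|M(1/|z|)$ near $0$.
\end{lem}

\begin{proof}
We have $dM=T(y)dy$ with $T(y)=F((y,\infty))$. So
\[
\sum_i\sigma_i^2\big(\widehat F_i(0)-\widehat F_i(z)\big)=z\int e^{-zy}dM(y).
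\]
Also $|\widehat F_i(0)-\widehat F_i(z)|\le C|z|M(1/|z|)\to0$. As $M$ is unbounded, Taylor's formula gives
\[
D(z)=z\int_0^\infty e^{-zy}dM(y)+o\big(|z|M(1/|z|)\big).
\]
For real $z$ the integral is at least $M(1/z)/e$, which proves the first claim.

For the second, the measures $dM(ry)/M(r)$ converge weakly on each $[0,Y]$ to $d(y^{1-\kappa})$, understood as $\Delta_0$ if $\kappa=1$. As $T$ is monotone, integration by parts gives
\[
\Big|\int_{Yr}^\infty e^{-\zeta y/r}T(y)dy\Big|\le2rT(Yr)\le2M(Yr)/Y\sim2Y^{-\kappa}M(r).
\]
Let $r\to\infty$, then $Y\to\infty$, and use $\int_0^\infty e^{-\zeta y}d(y^{1-\kappa})=\GE(2-\kappa)\zeta^{\kappa-1}$.
\end{proof}

\subsection{A convolution identity}

Assume either that $\Gamma$ is convergent, or that it is divergent and $M$ is unbounded and regularly varying of index $1-\kappa$, with $0<\kappa\le1$. Fix $t_0$, and let $\mathbb D,\Phi,D$ be as in Proposition \ref{struct}. Choose an open interval $J\ni t_0$, with $0\notin J$ if $t_0\ne0$, and $\epsilon_0>0$. Take them so small that on $\Omega=(0,2\epsilon_0]+\ii J$ the point $(z,\mathbf F(z))$ stays in a compact part of $\mathbb D$, the identity $DG=\Phi$ holds, and so does the last estimate of Lemma \ref{D} when it applies. In all cases $1/D(z)=O(1/\operatorname{Re}z)$ on $\Omega$.

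For $\chi\in C_c^\infty(J)$, $\Psi$ holomorphic on $\mathbb D$ and $k\ge1$, define
\[
V_k[\chi,\Psi](r)=\lim_{\epsilon\downarrow0}\frac1{2\pi}\int\chi(t)\,(\Psi D^{-k})(\epsilon+\ii t)\,e^{\ii rt}dt.
\]
By Fubini's theorem, $V_1[\chi,\Phi]=\check\chi*U$.

\begin{lem}\label{ident}
The limit exists. It is locally bounded and decreases rapidly as $r\to-\infty$. With $\Psi_i=D\,\partial_i\Psi-k\Psi\,\partial_iD$ for $0\le i\le l$, one has
\begin{equation}\label{key}
\begin{split}
rV_k[\chi,\Psi](r)={}&V_{k+1}[\ii\chi',D\Psi](r)-V_{k+1}[\chi,\Psi_0](r)\\
&+\sum_{i=1}^l\int V_{k+1}[\chi,\Psi_i](r-y)\,yF_i(dy).
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Let $W=\Psi D^{-k}$ and $n\ge k$. Let $\varrho$ be a smooth function equal to $1$ near $0$ and to $0$ on $[\epsilon_0,\infty)$. Put
\[
\tilde\chi(a+\ii t)=\varrho(a)\sum_{j\le n}\chi^{(j)}(t)\frac{(-\ii a)^j}{j!},
\]
so that $(\partial_a+\ii\partial_t)\tilde\chi=O(a^n)$. For $0\le\epsilon\le\epsilon_0$ set
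\[
\mathcal I_\epsilon(a)=\frac1{2\pi}\int\tilde\chi(a+\ii t)W(\epsilon+a+\ii t)e^{r(a+\ii t)}dt.
\]
As $W$ is holomorphic, $\mathcal I_\epsilon'(a)$ is the same integral with $\tilde\chi$ replaced by $(\partial_a+\ii\partial_t)\tilde\chi$. So $\mathcal I'_\epsilon(a)=O(a^{n-k}e^{ra})$, uniformly in $\epsilon$. Therefore $\mathcal I_\epsilon(0)=-\int_0^{\epsilon_0}\mathcal I_\epsilon'$ converges as $\epsilon\downarrow0$, and is bounded by $C\int_0^{\epsilon_0}a^{n-k}e^{ra}da$. Since $n$ is arbitrary, this proves the first assertions, uniformly in $\epsilon$. It also gives
\begin{equation}\label{shift}
V_k[\chi,\Psi](r)=\mathcal I_0(1/r)+O(1/r)\qquad(r\to+\infty).
\end{equation}

For $\epsilon>0$, integration by parts gives $r\int\chi We^{\ii rt}dt=\int(\ii\chi'W-\chi W')e^{\ii rt}dt$. Here $W'=(\Psi_0+\sum_{i\ge1}\widehat F_i'\Psi_i)D^{-k-1}$ and $-\widehat F_i'(z)=\int ye^{-zy}F_i(dy)$. This is \eqref{key} before the limit, with $e^{-\epsilon y}F_i(dy)$ in place of $F_i(dy)$. The uniform bounds allow us to let $\epsilon\downarrow0$.
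\end{proof}

\subsection{Renewal estimates and proof of (ii)$\Rightarrow$(i) in Theorem \ref{main}}

Let $\Gamma$ be divergent, with $M$ unbounded and regularly varying of index $1-\kappa$. Put
\[
\beta_k(r)=\frac{r^{k-1}}{M(r)^k},\qquad C_k=\frac1{\GE(k\kappa)\,\GE(2-\kappa)^k}.
\]
The function $\beta_k$ is regularly varying of index $k\kappa-1$. We write $\chi\Psi(0)$ for $\chi(0)\Psi(0)$, read as $0$ if $t_0\ne0$. For $0<\eta\le\frac14$, let $N_k(\eta,r)$ be the contribution of $y>(1-\eta)r$ to the sum in \eqref{key}.

\begin{prop}\label{induc}
Assume $I(\frac14)<\infty$. For all $\chi,\Psi$ and all $k\ge2$,
\begin{equation}\label{Vk}
V_k[\chi,\Psi](r)=\big(C_k\,\chi\Psi(0)+o(1)\big)\beta_k(r)\qquad(r\to+\infty).
\end{equation}
For all $k\ge1$,
\begin{gather}
\lim_{\eta\to0}\limsup_{r\to\infty}\Big|\frac{V_k[\chi,\Psi](r)}{\beta_k(r)}-C_k\,\chi\Psi(0)-\frac{N_k(\eta,r)}{r\beta_k(r)}\Big|=0,\label{split}\\
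\limsup_{r\to\infty}\frac{|N_k(\eta,r)|}{r\beta_k(r)}\le C\eta^{(k-1)\kappa}I(\eta),\label{rest}
\end{gather}
with $C$ independent of $\eta$.
\end{prop}

\begin{proof}
\emph{Formula \eqref{Vk} holds when $k\kappa>1$.} In this case $\beta_k\to\infty$. If $t_0\ne0$, then $V_k$ is bounded and we are done. If $t_0=0$, then \eqref{shift} gives, with $\zeta=1+\ii\tau$,
\[
\frac{V_k[\chi,\Psi](r)}{\beta_k(r)}=\frac1{2\pi}\int(\tilde\chi\Psi)(\zeta/r)\Big(\frac{M(r)}{rD(\zeta/r)}\Big)^ke^\zeta d\tau+o(1).
\]
Fix $\kappa'$ with $1/k<\kappa'<\kappa$. By Lemma \ref{D} and Potter's bounds, the integrand is $O(|\zeta|^{-k\kappa'})$. It tends to $\chi\Psi(0)\GE(2-\kappa)^{-k}\zeta^{-k\kappa}e^\zeta$. We conclude by Laplace's formula $\frac1{2\pi}\int\zeta^{-k\kappa}e^\zeta d\tau=1/\GE(k\kappa)$.

\emph{Descending induction.} Assume \eqref{Vk} at rank $k+1$, for all $\chi$ and $\Psi$. We prove \eqref{split} and \eqref{rest} at rank $k$. Together they give \eqref{Vk} at rank $k$ when $k\ge2$, since $I(\eta)\le I(\frac14)$.

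Note that $M(r)\beta_{k+1}(r)=r\beta_k(r)$. So the first two terms on the right of \eqref{key} are $o(r\beta_k(r))$. By Proposition \ref{struct}, $\chi\Psi_i(0)=k\sigma_i^2\chi\Psi(0)$ for $i\ge1$. Hence, uniformly for $0\le u\le1-\eta$,
\[
V_{k+1}[\chi,\Psi_i](r-ur)=\big(k\sigma_i^2C_{k+1}\chi\Psi(0)(1-u)^{(k+1)\kappa-1}+o(1)\big)\beta_{k+1}(r).
\]
By the monotone density theorem, for $u>0$,
\[
\int_{[0,ur]}yF(dy)=M(ur)-urT(ur)\sim\kappa u^{1-\kappa}M(r).
\]
So the contribution of $y\le(1-\eta)r$ to the sum in \eqref{key}, divided by $r\beta_k(r)$, tends to
\[
k\kappa\,C_{k+1}\,\chi\Psi(0)\int_{[0,1-\eta]}(1-u)^{(k+1)\kappa-1}d(u^{1-\kappa}).
\]
As $\eta\to0$ the integral tends to $\GE(2-\kappa)\GE((k+1)\kappa)/\GE(k\kappa+1)$, also when $\kappa=1$. The whole expression thus tends to $C_k\chi\Psi(0)$. This proves \eqref{split}.

The function $v/M(v)$ is nondecreasing and unbounded. So for $1\le v\le\eta r$,
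\[
|V_{k+1}[\chi,\Psi_i](v)|\le C\beta_{k+1}(v)\le C\beta_2(v)\big(\eta r/M(\eta r)\big)^{k-1}.
\]
Since $r\beta_k(r)=(r/M(r))^k$, the range $(1-\eta)r<y\le r-1$ obeys the bound \eqref{rest}. By rapid decrease at $-\infty$, the range $y>r-1$ contributes at most $C(\ell+o(1))\,r/M(r)$, with $\ell$ as in \eqref{ell}. This is $o(r\beta_k(r))$ if $k\ge2$. For $k=1$ it obeys \eqref{rest}, by \eqref{ell}.
\end{proof}

Assume (ii). Then \eqref{split} and \eqref{rest} give \eqref{Vk} for $k=1$ too. Take $\Psi=\Phi$ and use a partition of unity in $t$. For every $\chi\in C_c^\infty(\R)$ we get
\[
\check\chi*U(r)=\big(C_1\|\mu_\xx\|\chi(0)+o(1)\big)/M(r).
\]
Lemma \ref{stone} gives \eqref{formula}, and hence (i).

We now check the last sentence of Theorem \ref{main}. If $\kappa>\frac12$, then $\sup_{[1,\eta r]}\beta_2\sim\eta^{2\kappa-1}\beta_2(r)$. Also $F([(1-\eta)r,\infty))\le2M(r)/r$. So $I(\eta)\le2\eta^{2\kappa-1}$. If instead $v_{P_i}(R)=O(e^{\delta R}M(R)/R^2)$ for all $i$, then $F([y,y+1])=O(M(y)/y^2)$. Karamata's theorem then gives
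\[
I(\eta)\le C\limsup_{r\to\infty}\frac{M(r)^2}{r^2}\int_1^{\eta r}\beta_2=O(\eta^{2\kappa}).
\]

\subsection{Proof of (i)$\Rightarrow$(ii) in Theorem \ref{main}}

Take $\xx=\oo$. Assume that $g(r)=e^{-\delta r}v_\Gamma(r)$ is regularly varying of index $\kappa-1$.

\smallskip
\emph{Step 1: $M$ is regularly varying.} We have $U([0,r])=g(r)+\delta\int_0^rg\sim\delta rg(r)/\kappa$. Hence $G(1/r)\sim\delta\,\GE(\kappa)\,rg(r)$. Proposition \ref{struct}(c) and the first part of Lemma \ref{D} give
\[
\int e^{-y/r}dM(y)\sim\frac1{\delta\,\GE(\kappa)\,g(r)}.
\]
By Karamata's Tauberian theorem, $M(r)\sim C_1/(\delta g(r))$. So $M$ is regularly varying of index $1-\kappa$, and $U$ satisfies the conditions of Lemma \ref{stone} with $w=1/M$ and $c=C_1$.

\smallskip
\emph{Step 2: $I(\frac14)<\infty$.} Fix $i$. Choose $g_0\in\Gamma$ and an open neighbourhood $O$ of $\xi_i$ in $Z$ with $g_0O\cap O=\emptyset$. The set $S=\{\gamma:\gamma\oo\notin O\}$ contains $\gamma$ or $g_0\gamma$, for every $\gamma$. By Step 1, there are $c,C>0$ such that $U_S=\sum_{\gamma\in S}e^{-\delta|\gamma|}\Delta_{|\gamma|}$ gives mass at least $c/M(v)$ to $[v-C,v+C]$, for all $v\ge1$. As $M$ is nondecreasing, after changing the constants,
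\begin{equation}\label{UU}
U_S*U_S([v-C,v+C])\ge c\,\beta_2(v)\qquad(v\ge1).
\end{equation}
For large $r$, consider the triples $(\gamma_1,p,\gamma_2)\in S\times P_i\times S$ with $\frac34r\le|p|\le r-1$ and $\big||\gamma_1|+|p|+|\gamma_2|-r\big|\le C$. Put $\gamma=\gamma_1^{-1}p\gamma_2$. By Lemma \ref{geo}(ii), the points $p^{-1}\oo$ and $p\gamma_2\oo$ are close to $\xi_i$. So
\[
|\gamma|=|\gamma_1|+|p|+|\gamma_2|-2(p^{-1}\oo|\gamma_2\oo)-2(\gamma_1\oo|p\gamma_2\oo)=r+O(1).
\]

Each $\gamma$ comes from boundedly many triples. Indeed, the segment $\gamma_1[\oo,\gamma\oo]=[\gamma_1\oo,p\gamma_2\oo]$ passes at bounded distance from $\oo$ and from $p\oo$, within $r/4+O(1)$ of its ends. Its midpoint is therefore at bounded distance from a point of $[\oo,p\oo]$ which is at least $r/4-O(1)$ away from both $\oo$ and $p\oo$. For large $r$ this midpoint lies in $\mathcal H_i$. As the horoballs are disjoint, $\gamma$ determines the coset $P_i\gamma_1$, and then $P_i\gamma_2=P_i\gamma_1\gamma$. Each coset meets $S$ in boundedly many elements, because $P_i$ acts properly on $Z\setminus\{\xi_i\}$.

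Summing over the triples and using \eqref{UU}, we obtain
\[
\int_{[3r/4,\,r-1]}\beta_2(r-y)F_i(dy)\le C'\,U([r-C',r+C'])=O(1/M(r)).
\]
So $I(\frac14)$ is finite, and so is $\ell$.

\smallskip
\emph{Step 3: $\ell=0$.} Proposition \ref{induc} now applies. Take $t_0=0$, $k=1$ and $\Psi=\Phi$. By Step 1, $M(r)V_1[\chi,\Phi](r)\to C_1\chi(0)$. So \eqref{split} gives, for every $\chi\in C_c^\infty(J)$,
\begin{equation}\label{N0}
\lim_{\eta\to0}\limsup_{r\to\infty}\frac{M(r)}r|N_1(\eta,r)|=0.
\end{equation}
Fix $\chi$ with $\chi(0)=1$ and put $Y_i=\operatorname{Re}V_2[\chi,\Phi_i]$. By \eqref{Vk}, $Y_i\sim C_2\sigma_i^2\beta_2$. Choose $v_0\ge1$ and $c>0$ with $Y_i\ge c\beta_2$ on $[v_0,\infty)$ for all $i$. The sign of $Y_i$ below $v_0$ is unknown, and we deal with this by averaging.

Let $\mathcal Y_i(v)=\int_{-\infty}^vY_i$. This function decreases rapidly at $-\infty$. It tends to $+\infty$ at $+\infty$, since $2\kappa-1>-1$. Replacing $\chi$ by $\chi_H(t)=\chi(t)\int_0^He^{\ii vt}dv$ replaces $Y_i$ by $Y_i^H(v)=\mathcal Y_i(v+H)-\mathcal Y_i(v)$. For large $H$:

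$\bullet$ $Y_i^H\ge0$ on $[v_0,\infty)$;

$\bullet$ $Y_i^H\ge K_H$ on $[-H/2,v_0]$, where $K_H\to\infty$ as $H\to\infty$;

$\bullet$ $Y_i^H(v)\ge\min(\mathcal Y_i(v+H),0)-|\mathcal Y_i(v)|$ for $v\le-H/2$.

\noindent So the negative part of $Y_i^H(v)$ is at most $\varphi(v)+\varphi(v+H)$, for a bounded, rapidly decreasing function $\varphi$ independent of $H$. For the test function $\chi_H$ it follows that
\[
\frac{M(r)}r\operatorname{Re}N_1(\eta,r)\ge c'K_H\,M(r)F([r,r+1])-C\ell-o(1)\qquad(r\to\infty),
\]
with $c',C>0$ independent of $H$ and $\eta$. By \eqref{N0}, $(c'K_H-C)\ell\le0$. Taking $H$ large gives $\ell=0$.

\smallskip
\emph{Step 4: conclusion.} Return to $\chi$. Since $\ell=0$, the range $y>r-v_0$ contributes $o(r/M(r))$ to $N_1(\eta,r)$, and nothing to $I(\eta)$. On the remaining range, $Y_i(r-y)\ge c\beta_2(r-y)$ and $y\ge\frac34r$. Hence
\[
I(\eta/2)\le C\limsup_{r\to\infty}\frac{M(r)}r|N_1(\eta,r)|.
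\]
By \eqref{N0} this tends to $0$ with $\eta$. Theorem \ref{main} is proved. \qed

\subsection{Convergent groups: proof of Theorem \ref{conv}}

Here $D=1$. So $V[\chi,\Psi]=V_k[\chi,\Psi]$ is independent of $k$, bounded and continuous, and $\Psi_i=\partial_i\Psi$. By Lemma \ref{stone}, $F_i(r+\cdot)/w(r)$ tends vaguely to $\delta c_i$ times Lebesgue measure. In particular $F_i([r,r+1])=O(w(r))$. Fix an irrational $\beta$ with $0<\beta<\min(1,\alpha-1)$. Then $w(r)=O(r^{-1-\beta})$ and $\int_{[0,r]}yF_i(dy)=O(r^{1-\beta})$.

Suppose that every $V[\chi,\Psi]$ is $O(r^{-j\beta}+w(r))$ at $+\infty$. This holds for $j=0$. In \eqref{key}, the first two terms and the range $y\le r/2$ contribute $O\big(r^{1-\beta}(r^{-j\beta}+w(r))\big)$. Summing over unit intervals, the range $y>r/2$ contributes $O\big(rw(r)(1+r^{1-j\beta})\big)$. So the hypothesis holds for $j+1$. After finitely many steps, every $V[\chi,\Psi]$ is $O(w(r))$ at $+\infty$, and in particular integrable.

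Use \eqref{key} once more. The first two terms and the range $y\le r/2$ now contribute $o(rw(r))$. For $y>r/2$, the measure $yF_i(dy)$ gives mass $O(rw(r))$ to unit intervals, and the suprema of $|V[\chi,\Psi_i]|$ over the intervals $[j,j+1]$ are summable. Vague convergence and Fourier inversion therefore give
\[
\frac{V[\chi,\Psi](r)}{w(r)}\longrightarrow\sum_i\delta c_i\int_\R V[\chi,\Psi_i]=\sum_i\delta c_i\,\chi(0)\,\partial_i\Psi(0),
\]
the limit being $0$ if $t_0\ne0$. Take $\Psi=\Phi$ and use a partition of unity in $t$. Proposition \ref{struct}(b) and Lemma \ref{stone} finish the proof. \qed

\subsection{Proof of Corollary \ref{cor}}

Every regularly varying function is equivalent to a smooth function $w$ with $(\log w)'\to0$ and $(\log w)''\to0$ \cite[Section 1.8]{BGT}. For the metrics of Theorem \ref{exist}, integration by parts gives $F_i((R,\infty))\sim\delta c_i\int_R^\infty w$, because $w(R)=o(\int_R^\infty w)$.

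For (a), take the divergent metric with $w(R)\sim L(R)/R^{1+\kappa}$. Then $M(R)\sim CR^{1-\kappa}L(R)$ and $v_{P_i}(R)=O(e^{\delta R}M(R)/R^2)$. So Theorem \ref{main} applies.

For (b), take the convergent metric with $w(R)\sim L(R)/R^\alpha$ and apply Theorem \ref{conv}.

For (c), fix $\beta$ with $\kappa<\beta<1-\kappa$. Let $\varphi$ be smooth and supported in $[-1,1]$, with $0\le\varphi\le\varphi(0)=1$. Take the divergent metric with, for large $R$,
\[
\log w(R)=-(1+\kappa)\log R+(1+\kappa-\beta)\sum_{k\ge1}k\,\varphi\Big(\frac{R-e^k}{k^2}\Big).
\]
The first two derivatives of $\log w$ tend to $0$. The $k$-th bump adds $O(k^2e^{-\beta k})$ to the integral of $w$, so $\int_R^\infty w\sim R^{-\kappa}/\kappa$. But at $R=e^k$ we have $w(R)=R^{-\beta}$. Along this sequence,
\[
R^{1-\kappa}e^{-\delta R}v_\Gamma(R)\ge R^{1-\kappa}e^{-\delta R}v_{P_1}(R)\sim c_1R^{1-\kappa-\beta}\longrightarrow\infty.\qquad\Box
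\]

\end{document}
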